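# A Grothendieck space with the Schur property, and a Grothendieck space whose bidual is not Grothendieck

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in ZFC, an infinite-dimensional Grothendieck space with the Schur and Radon–Nikodým properties. Thus a non-reflexive Grothendieck space need not contain $c_0$, and a Grothendieck space need not have Pełczyński's property (V). More generally, every Banach space $E$ of density at most the continuum embeds isometrically in a Grothendieck $\mathcal L_\infty$-space $X$ such that $X/E$ has the Schur and Radon–Nikodým properties. We also give an explicit Grothendieck Banach lattice whose bidual is not Grothendieck.

## 1. Introduction

A Banach space $X$ is *Grothendieck* if every weak\*-null sequence in $X^*$ is weakly null. It has *property (V)* if every non-weakly compact operator on $X$ is an isomorphism on some copy of $c_0$. It has the *Schur property* if every weakly null sequence in $X$ is norm null. We write RNP for the Radon–Nikodým property and $\mathfrak c$ for $2^{\aleph_0}$.

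We consider two questions from the structural study of Grothendieck spaces initiated by Diestel [6] and surveyed by González and Kania [7].

1. Does every Grothendieck space have property (V)? This is [7, Problem 4]. Does every non-reflexive Grothendieck space at least contain $c_0$?
2. Is the bidual of a Grothendieck space always Grothendieck?

### Previous results

Property (V) holds for $C(K)$-spaces (Pełczyński [15]), for $H^\infty$ (Bourgain [2]) and for C\*-algebras (Pfitzner [16]). It also holds for Grothendieck spaces that are complemented in Banach lattices (see [7, §3.2]). In 2026, Li, Luo, Wu and Zhou [12] proved that $\ell_\infty(E)$ is Grothendieck for super-reflexive $E$, again by establishing (V).

In the negative direction, Haydon [8] constructed a non-reflexive Grothendieck space not containing $\ell_\infty$. Under CH, Talagrand [17] constructed one with no quotient isomorphic to $\ell_\infty$. Both are $C(K)$-spaces, so they have (V) and contain $c_0$.

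Bourgain and Delbaen [3] constructed $\mathcal L_\infty$-spaces with the Schur property. Bourgain and Pisier [4] embedded every separable space $E$ in an $\mathcal L_\infty$-space $X$ such that $X/E$ has the Schur property and the RNP. López-Abad [13] removed the separability assumption. In 2026, Patri [14] showed that a realization of López-Abad's construction has a quotient $c_0$, so it is not Grothendieck. He records [7, Problem 4] as open and asks whether an infinite-dimensional space can be both Schur and Grothendieck.

Question 2 has a positive answer for $\mathcal L_\infty$-spaces, whose biduals are injective, and for C\*-algebras, by [16].

### New results

**Theorem A.** *Let $E$ be a Banach space of density at most $\mathfrak c$, and let $\lambda_0>1$. There is a Grothendieck $\mathcal L_{\infty,\lambda_0}$-space $X$ containing $E$ isometrically such that $X/E$ has density $\mathfrak c$, the Schur property and the RNP.*

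Taking $E=\{0\}$ gives an infinite-dimensional Grothendieck space with the Schur property and the RNP. An infinite-dimensional Schur space is non-reflexive and contains no copy of $c_0$, so its identity operator witnesses the failure of (V). This answers both parts of Question 1 negatively, and Patri's question positively.

The Schur property, the RNP and the property of not containing $c_0$ are three-space properties [5]. Hence every space of density at most $\mathfrak c$ having one of them embeds in a Grothendieck space having the same one.

**Theorem B.** *There is a Grothendieck Banach lattice $Z$ of functions on a countable set such that $Z^{**}$ contains a $1$-complemented isometric copy of $\ell_1$. In particular, $Z^{**}$ is not Grothendieck.*

Scalars are real throughout. Complexification gives complex counterexamples to both questions. We do not address whether *dual* Grothendieck spaces have (V).

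### Method and credits

Our starting point is the method of Kiwerski and Tomaszewski [10]: factor through finite-dimensional pieces, then assemble the pieces by a limit along an ultrafilter. The device has classical roots; see for example Johnson [9]. We use it twice.

- Applied to $\ell_\infty^m$-pieces, as in [10, §4.2], it lifts functionals to measures. We use this lifting to reduce the Grothendieck property to the existence of centres for certain sequences (Section 2).
- Applied to $\ell_1^n$-pieces, as in [10, §3.4], it projects $(\bigoplus_n\ell_1^n)_{\ell_\infty}$ onto $\ell_1$. We modify that space so that the projection survives only in the bidual (Section 5).

A centre can be adjoined by adding a single dimension. In Section 4 we interleave such steps with the steps of Bourgain and Pisier. Our parameter $\theta$ expresses their notion of an admissible embedding in dual form, and Section 3 adapts their arguments. The counting argument with an almost disjoint family is inspired by Haydon [8].

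We use the following standard facts. For the first two, see [1].

**Subsequence splitting.** Let $\mu$ be a finite measure. Every bounded sequence in $L_1(\mu)$ has a subsequence that is the sum of a weakly convergent sequence and a disjointly supported sequence. Weakly convergent sequences in $L_1(\mu)$ are uniformly integrable.

**Local reflexivity.** Let $H\subset X^{**}$ be finite-dimensional, let $\Gamma\subset X^*$ be finite, and let $c>1$. There is $T:H\to X$ with $\|T\|\le c$ that is the identity on $H\cap X$ and satisfies $f(T\xi)=\xi(f)$ for $\xi\in H$ and $f\in\Gamma$.

**Martingales** (see [11]). If $Y$ fails the RNP, there are $\delta>0$ and a uniformly bounded $Y$-valued martingale $(M_n)$, adapted to finite $\sigma$-algebras, with $\mathbb E\|M_{n+1}-M_n\|\ge\delta$ for all $n$.

## 2. A criterion for the Grothendieck property

**Proposition 1.** *Let $1<\lambda\le 21/20$. Suppose that a Banach space $X$ has a dense linear subspace $V$ with the following properties.*

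**(L)** *Every finite-dimensional subspace of $V$ lies in the range of a linear map $b:\ell_\infty^m\to V$ satisfying $\lambda^{-1}\|u\|\le\|bu\|\le\|u\|$ for all $u$.*

**(C)** *If $(x_n)\subset V$ and $\|x_n\pm x_m\|\le1$ for all $n\ne m$, then some $z\in V$ satisfies $\|x_n-z\|\le4/5$ for infinitely many $n$.*

*Then $X$ is Grothendieck.*

*Proof.* Let $\Omega=B_{X^*}$ with the weak\* topology. Let $j:X\to C(\Omega)$ be the canonical isometry, and write $M(\Omega)=C(\Omega)^*$.

**Step 1: lifting functionals.** For each finite-dimensional $F\subset V$, take $b$ as in (L). Extend the map $jbu\mapsto u$ coordinatewise, by Hahn–Banach, to an operator $C(\Omega)\to\ell_\infty^m$ of norm at most $\lambda$. Composing with $b$ gives $R_F:C(\Omega)\to X$ with $\|R_F\|\le\lambda$ and $R_Fjx=x$ for $x\in F$.

Let $\mathcal U$ be an ultrafilter on the set of these $F$ that contains every set $\{F:F\supset F_0\}$. Define $L:X^*\to M(\Omega)$ by
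$$\langle Lf,u\rangle=\lim_{\mathcal U}f(R_Fu).$$
Then $L$ is linear, $\|L\|\le\lambda$ and $j^*L=\mathrm{id}_{X^*}$. We regard bounded Borel functions $h$ on $\Omega$ as elements of $M(\Omega)^*$. Then
$$L^*h\in X^{**},\qquad \|L^*h\|\le\lambda\|h\|_\infty,\qquad L^*(jx)=x\quad(x\in X).\tag{1}$$

**Step 2: normalizing a bad sequence.** Suppose that $X$ is not Grothendieck. Then there is a weak\*-null sequence $(f_n)\subset X^*$ with no weakly convergent subsequence. The measures $Lf_n$ lie in $L_1(\mu)$ for a single finite regular measure $\mu$. After passing to a subsequence,
$$Lf_n=\alpha_n+\nu_n,$$
where $(\alpha_n)$ converges weakly, the $\nu_n$ are concentrated on disjoint Borel sets, and $\|\nu_n\|\to c$. We have $c>0$, since otherwise $f_n=j^*Lf_n$ would converge weakly. So we may assume that every $\nu_n\neq0$.

Put $c_n=\|\nu_{2n}\|+\|\nu_{2n+1}\|$ and
$$\sigma_n=\frac{\nu_{2n}-\nu_{2n+1}}{c_n},\qquad
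\beta_n=\frac{\alpha_{2n}-\alpha_{2n+1}}{c_n},\qquad
d_n=\frac{f_{2n}-f_{2n+1}}{c_n}.$$
The $\sigma_n$ have norm one and are concentrated on disjoint Borel sets $S_n$. The sequence $(\beta_n)$ is weakly null, $(d_n)$ is weak\*-null, and $Ld_n=\sigma_n+\beta_n$. Define
$$\varphi_n=j^*\sigma_n=d_n-j^*\beta_n.$$
Then $(\varphi_n)$ is weak\*-null and $\|\varphi_n\|\le1$. Moreover,
$$L\varphi_n=\sigma_n+\gamma_n,\qquad\text{where }\gamma_n=\beta_n-Lj^*\beta_n.$$
The sequence $(\gamma_n)$ is weakly null, so it is uniformly integrable with respect to a finite control measure. Since the $S_n$ are disjoint, $|\gamma_n|(S_n)\to0$.

**Step 3: choosing almost norming vectors.** Put $\Lambda=11/10$ and $\varepsilon=1/200$. Fix a free ultrafilter $\mathcal V$ on $\mathbb N$. The formula $p(B)=\lim_{\mathcal V}|\sigma_n|(B)$ defines a finitely additive probability on the Borel subsets of $\Omega$. For $x\in X$, let
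$$O(x)=\{t\in\Omega:|jx(t)|>1/10\}.$$
We construct $x_k\in X$ and $n_1<n_2<\cdots$ such that
$$\|x_k\|\le\Lambda,\quad \varphi_{n_k}(x_k)\ge1-2\varepsilon,\quad p(O(x_k))<\varepsilon2^{-k},\quad \|x_k\pm x_l\|\le\Lambda^2\ \ (l<k).\tag{2}$$

Suppose this has been done for all $l<k$, and let $O=\bigcup_{l<k}O(x_l)$. Since $p(O)<\varepsilon$, infinitely many $n$ satisfy both $|\sigma_n|(O)<\varepsilon$ and $|\gamma_n|(S_n)<\varepsilon$. Choose a finite set $J$ of such integers, all larger than the earlier $n_l$, with $11/|J|<\varepsilon2^{-k}$.

For $n\in J$, let $h_n$ be a Borel sign function of $\sigma_n$ multiplied by $1_{S_n\setminus O}$, and let $\xi_n=L^*h_n$. Then
$$\xi_n(\varphi_n)=\int h_n\,d(\sigma_n+\gamma_n)\ge1-2\varepsilon.$$
The $h_n$ have disjoint supports. Also $\|h_n\pm jx_l\|_\infty\le\Lambda$ for $l<k$, because $|jx_l|\le1/10$ wherever $h_n\ne0$. So (1) gives, for all choices of signs,
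$$\Big\|\sum_{n\in J}\pm\xi_n\Big\|\le\lambda,\qquad\|\xi_n\pm x_l\|\le\lambda\Lambda.$$

Apply local reflexivity to the span of the $\xi_n$ and the $x_l$, with $\Gamma=\{\varphi_n:n\in J\}$ and constant $\Lambda/\lambda>1$. We obtain $y_n\in X$, for $n\in J$, with
$$\varphi_n(y_n)\ge1-2\varepsilon,\qquad\Big\|\sum_{n\in J}\pm y_n\Big\|\le\Lambda,\qquad\|y_n\pm x_l\|\le\Lambda^2.$$
The middle inequality says that $\sum_{n\in J}|jy_n|\le\Lambda$ pointwise. Hence $\|y_n\|\le\Lambda$, and each point of $\Omega$ lies in at most $11$ of the sets $O(y_n)$. It follows that $p(O(y_n))\le11/|J|$ for some $n\in J$. Setting $n_k=n$ and $x_k=y_n$ gives (2).

**Step 4: contradiction.** Choose $v_k\in V$ with $\|v_k-x_k\|\le0.005$. Since $\Lambda^2=1.21$, we have $\|v_k\pm v_l\|\le1.22$ for $k\ne l$. By (C) and scaling, some $z$ satisfies $\|v_k-z\|\le0.976$ for infinitely many $k$. For these $k$,
$$\varphi_{n_k}(z)\ge\varphi_{n_k}(x_k)-\|x_k-z\|\ge0.99-0.981=0.009.$$
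This is impossible, because $(\varphi_n)$ is weak\*-null. ∎

## 3. A criterion for the Schur property and the RNP

**Proposition 2.** *Let $Y$ be a Banach space and let $0<\theta<1$. Let $G\subset Y$ satisfy $\|f\|=\sup_{g\in G}|f(g)|$ for all $f\in Y^*$. Suppose that*
$$D=\{f\in B_{Y^*}:|f(g)|\le\theta\text{ for all but finitely many }g\in G\}$$
*is weak\*-dense in $B_{Y^*}$. Then $Y$ has the Schur property and the RNP.*

*Proof.* For $f\in D$, let $F_f$ be the finite-dimensional span of $\{g\in G:|f(g)|>\theta\}$. Let $F\supset F_f$ be finite-dimensional. Testing on $G$ shows that
$$f\pm(1-\theta)h\in B_{Y^*}\qquad\text{for every }h\in B_{Y^*}\cap F^\perp.\tag{3}$$
Taking the supremum over $h$ gives
$$\|y\|\ge f(y)+(1-\theta)\operatorname{dist}(y,F)\qquad(y\in Y).\tag{4}$$

**The Schur property.** Suppose that $(y_n)$ is normalized and weakly null. For each finite-dimensional $F$,
$$\liminf_n\operatorname{dist}(y_n,F)\ge1/2.$$
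Indeed, suppose that $\|y_n-v_n\|\le c<1/2$ along a subsequence, with $v_n\in F$. We may assume that $v_n\to v$. Weak lower semicontinuity of the norm gives $\|v\|\le c$, and then $1\le2c$, which is false.

Consider the relatively weak\*-open sets
$$W_N=\{f\in B_{Y^*}:|f(y_n)|>(1-\theta)/4\text{ for some }n\ge N\}.$$
Let $U\subset B_{Y^*}$ be nonempty and relatively weak\*-open. Choose $f\in D\cap U$. There is a finite-dimensional $F\supset F_f$ such that every member of $B_{Y^*}$ agreeing with $f$ on $F$ lies in $U$. Choose $n\ge N$ and $h\in B_{Y^*}\cap F^\perp$ with $h(y_n)>1/4$. By (3), both functionals $f\pm(1-\theta)h$ lie in $U$, and at least one of them lies in $W_N$.

Thus every $W_N$ is dense. By Baire's theorem, some $f$ lies in all the $W_N$. Then $f(y_n)\not\to0$, a contradiction.

**The RNP.** Let $(M_n)$ be a uniformly bounded martingale adapted to finite $\sigma$-algebras $\Sigma_n$. Put $s=\sup_n\mathbb E\|M_n\|$. Fix $\varepsilon>0$ and choose $k$ with $\mathbb E\|M_k\|>s-\varepsilon$.

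For each atom $A$ of $\Sigma_k$, density of $D$ gives $f_A\in D$ with $f_A(M_k)>\|M_k\|-\varepsilon$ on $A$. Let $F=\sum_AF_{f_A}$. For $n\ge k$, inequality (4) and the martingale property give
$$s\ge\sum_A\int_Af_A(M_n)+(1-\theta)\mathbb E\operatorname{dist}(M_n,F)
\ge s-2\varepsilon+(1-\theta)\mathbb E\operatorname{dist}(M_n,F).$$
So $\mathbb E\operatorname{dist}(M_n,F)\le2\varepsilon/(1-\theta)$.

Choose $h_1,\dots,h_r\in B_{Y^*}$ with $\|v\|\le2\max_i|h_i(v)|$ for $v\in F$. Then
$$\|y\|\le2\max_i|h_i(y)|+3\operatorname{dist}(y,F)\qquad(y\in Y).$$
Each scalar martingale $(h_i(M_n))_n$ converges in $L_1$. Therefore
$$\limsup_n\mathbb E\|M_{n+1}-M_n\|\le\frac{12\varepsilon}{1-\theta}.$$
Since $\varepsilon$ is arbitrary, $\mathbb E\|M_{n+1}-M_n\|\to0$. Hence $Y$ has the RNP. ∎

## 4. Proof of Theorem A

Fix constants
$$1<\lambda<\min\{\lambda_0,21/20\},\qquad\max\{1/\lambda,\,0.96\}<\theta<1.$$

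### 4.1. Stages

Consider a pair $(V,G)$, where $V\supset E$ is a vector space and $G\subset V$ spans $V$. Define
$$\begin{aligned}
K&=\{f:V\to\mathbb R\text{ linear}:|f(g)|\le1\text{ for all }g\in G\},\\
K^0&=\{f\in K:f|_E=0\},\\
D&=\{f\in K^0:|f(g)|\le\theta\text{ for all but finitely many }g\in G\}.
\end{aligned}$$
These sets carry the topology of pointwise convergence on $V$. We call the elements of $G$ *generators*.

Call $(V,G)$ a *stage* if $K$ separates the points of $V$ and $D$ is dense in $K^0$. In that case $\|v\|=\sup_{f\in K}|f(v)|$ is a norm on $V$. Every generator has norm at most one, so the dual unit ball is exactly $K$.

We say that $(V',G')$ *extends* $(V,G)$ if $V\subset V'$, $G\subset G'$, and the following holds.

**(E)** Every $f\in K$ has a linear extension $f'$ to $V'$ with $|f'|\le\theta$ on $G'\setminus G$.

In this situation restriction maps $K'$ onto $K$, so the inclusion $V\subset V'$ is isometric.

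In the next two lemmas, the new generators take only finitely many values modulo $V$. So every linear functional on $V'$ that vanishes on $V$ has a positive multiple in $K'$. Together with (E), this shows that $K'$ separates points. To prove that $(V',G')$ is a stage extending $(V,G)$, it therefore suffices to check (E) and the density of $D'$.

### 4.2. Adjoining a copy of $\ell_\infty^m$

This is the step used by Bourgain and Pisier.

**Lemma 3.** *Let $(V,G)$ be a stage and let $F\subset V$ be finite-dimensional. There are a stage $(V',G')$ extending it, with $\dim V'/V<\infty$, and a linear map $b:\ell_\infty^m\to V'$ whose range contains $F$, such that $\lambda^{-1}\|u\|\le\|bu\|\le\|u\|$.*

*Proof.* Since $\theta\lambda>1$, a finite set of almost norming functionals gives a linear map $a:F\to\ell_\infty^m$ with
$$\theta^{-1}\|x\|\le\|ax\|\le\lambda\|x\|\qquad(x\in F).$$
Write $\mathbb R^m=a(F)\oplus W$, and form the external direct sum $V'=V\oplus W$. Put
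$$b(ax+w)=x+w,\qquad G'=G\cup\{bu:u\in\{-1,1\}^m\}.$$
Linear functionals $f'$ on $V'$ correspond to pairs $(f,\psi)$, where $f=f'|_V$ and $\psi=f'\circ b\in\ell_1^m$, subject only to $f|_F=\psi\circ a$. The maximum of $|f'|$ over the added generators is $\|\psi\|_1$.

If $f\in K$, then $f\circ a^{-1}$ has norm at most $\theta$ on $a(F)$. A Hahn–Banach extension gives $\psi$ with $\|\psi\|_1\le\theta$. This proves (E).

Clearly $\|b\|\le1$. If $\|\psi\|_1\le1/\lambda$, then $\psi\circ a$ has norm at most one on $F$, so it extends to some $f\in K$. The pair $(f,\psi)$ defines a member of $K'$. Hence $\|bu\|\ge\|u\|/\lambda$.

For density, let $f'\in(K')^0$ and $0<t<1$. The functional $tf'$ satisfies the finitely many new constraints strictly. Replace its restriction to $V$ by a sufficiently close element of $D$, and leave its values on $W$ unchanged. The result belongs to $(K')^0$. It belongs to $D'$ because only finitely many generators were added. So $tf'\in\overline{D'}$, and letting $t\to1$ finishes the proof. ∎

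### 4.3. Adjoining a centre

The next step adds infinitely many generators. The point is to preserve the density of $D$ by choosing a suitable subsequence.

**Lemma 4.** *Let $(V,G)$ be a stage such that the algebraic dimension of $V/E$ is less than $\mathfrak c$. Let $(x_n)\subset V$ satisfy $\|x_n\pm x_m\|\le1$ for $n\ne m$. There is a stage $(V\oplus\mathbb Rz,G')$ extending $(V,G)$ such that $\operatorname{dist}(z,V)\ge1/4$ and $\|x_n-z\|\le4/5$ for infinitely many $n$.*

*Proof.* The hypothesis gives
$$|f(x_n)|+|f(x_m)|\le1\qquad(f\in K,\ n\ne m).\tag{5}$$

**Choice of the subsequence.** Evaluation on a basis of $V/E$ embeds $K^0$ in a product of fewer than $\mathfrak c$ lines. So $K^0$ has a base $\mathcal B$ of cardinality less than $\mathfrak c$. Put
$$O_n=\{f\in K^0:|f(x_n)|>1/2\},\qquad N(U)=\{n:U\cap O_n\ne\emptyset\}\quad(U\in\mathcal B).$$
Take a family of $\mathfrak c$ infinite subsets of $\mathbb N$ with pairwise finite intersections. Each infinite set $N(U)$ is contained in at most one member of this family. Hence some member $A$ satisfies
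$$N(U)\not\subset A\quad\text{whenever }U\in\mathcal B\text{ and }N(U)\text{ is infinite}.\tag{6}$$

Let $V'=V\oplus\mathbb Rz$ and
$$G'=G\cup\{4z\}\cup\{\tfrac54(x_n-z):n\in A\}.$$
Write a functional on $V'$ as $(f,s)$, where $f$ is its restriction to $V$ and $s$ is its value at $z$. Then
$$K'=\{(f,s):f\in K,\ |s|\le\tfrac14,\ |f(x_n)-s|\le\tfrac45\text{ for all }n\in A\}.$$
Thus $\|x_n-z\|\le4/5$ for $n\in A$. Since $(0,1/4)\in K'$, we also have $\operatorname{dist}(z,V)\ge1/4$.

**Condition (E).** Let $f\in K$. If $|f(x_n)|\le1/2$ for all $n$, take $s=0$. Otherwise, by (5), there is exactly one $n_0$ with $1/2<|f(x_{n_0})|\le1$, and we take $s=0.24\operatorname{sign}f(x_{n_0})$. In both cases $|4s|\le0.96$, and $|f(x_n)-s|\le0.76$ for every $n$. So $(f,s)$ has modulus at most $0.96<\theta$ on all the added generators.

**Density.** Let $(f,s)\in K'$. By (5), for all but at most one $n$,
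$$\tfrac54|f(x_n)-s|\le\tfrac54\big(\tfrac12+\tfrac14\big)=\tfrac{15}{16}<\theta.$$
Consequently,
$$D'=\{(f,s)\in K':f\in D\}.$$

Now fix $(f,s)\in(K')^0$, a number $0<t<1$, and $U\in\mathcal B$ containing $tf$. It suffices to find $h\in D\cap U$ with $(h,ts)\in K'$.

*Case 1: $N(U)$ is infinite.* By (6), choose $n\in N(U)\setminus A$. The open set $U\cap O_n$ is nonempty, so it contains some $h\in D$. By (5), $|h(x_m)|<1/2$ for every $m\in A$. Hence $|h(x_m)-ts|\le3/4$ for every $m\in A$, as required.

*Case 2: $N(U)$ is finite.* The set
$$\{h\in U:|h(x_m)-ts|<4/5\text{ for all }m\in A\cap N(U)\}$$
is open in $K^0$ and contains $tf$. So it contains some $h\in D$. For $m\in A\setminus N(U)$ we have $|h(x_m)|\le1/2$, so the remaining constraints hold as well. ∎

### 4.4. The recursion

The vector space $\mathbb V=E\oplus c_{00}(\mathfrak c\times\mathbb N)$ has cardinality $\mathfrak c$. A *task* is either a finite-dimensional subspace of $\mathbb V$ or a sequence in $\mathbb V$. There are $\mathfrak c$ tasks. List them as $(\tau_\alpha)_{\alpha<\mathfrak c}$ so that each occurs $\mathfrak c$ times, and hence cofinally often.

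We construct stages $(V_\alpha,G_\alpha)$ for $\alpha\le\mathfrak c$, each extending all the earlier ones, with
$$V_\alpha\subset E\oplus c_{00}(\alpha\times\mathbb N).$$
In particular, $\dim V_\alpha/E<\mathfrak c$ whenever $\alpha<\mathfrak c$.

Start with $(V_0,G_0)=(E,B_E)$. This gives $E$ its original norm, and $D_0=K_0^0=\{0\}$.

To pass from $\alpha$ to $\alpha+1$, proceed as follows.

- If $\tau_\alpha$ is a finite-dimensional subspace of $V_\alpha$, apply Lemma 3.
- If $\tau_\alpha$ is a sequence in $V_\alpha$ satisfying the hypothesis of Lemma 4, apply that lemma.
- Otherwise, change nothing.

Place the finitely many new dimensions inside $c_{00}(\{\alpha\}\times\mathbb N)$.

At a limit ordinal $\alpha\le\mathfrak c$, take unions. For $\beta<\alpha$, any $f\in K_\beta$ can be extended to $V_\alpha$ by transfinite recursion, using (E) at each successor step. The extension has modulus at most $\theta$ on $G_\alpha\setminus G_\beta$. This proves (E) for the pair $\beta<\alpha$. It also shows that $K_\alpha$ separates points, and that every member of $D_\beta$ extends to a member of $D_\alpha$.

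To check density at $\alpha$, take $f\in K_\alpha^0$ and a finite subset of $V_\alpha$. That subset lies in some $V_\beta$ with $\beta<\alpha$. Approximate $f|_{V_\beta}$ on it by a member of $D_\beta$, and extend this member to an element of $D_\alpha$. Thus $(V_\alpha,G_\alpha)$ is a stage.

### 4.5. Conclusion

Let $X$ be the completion of $V=V_{\mathfrak c}$. It contains $E$ isometrically and has density at most $\mathfrak c$.

Since $\mathfrak c$ has uncountable cofinality, every countable subset of $V$ lies in some $V_\alpha$ with $\alpha<\mathfrak c$. Every task occurs cofinally often, and all the inclusions are isometric. Hence $V$ satisfies (L) and (C), and $X$ is Grothendieck by Proposition 1. By (L) and the usual small perturbation argument, $X$ is an $\mathcal L_{\infty,\lambda_0}$-space.

Let $q:X\to X/E$ be the quotient map. Then $K^0_{\mathfrak c}$ is the unit ball of $(X/E)^*=E^\perp$, and pointwise convergence on $V$ gives its weak\* topology. The set $q(G_{\mathfrak c})$ therefore satisfies the hypotheses of Proposition 2. So $X/E$ has the Schur property and the RNP.

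Finally, Lemma 4 is applied $\mathfrak c$ times, for instance to the zero sequence. The images in $X/E$ of the resulting vectors $z$ are $1/4$-separated. Hence $X/E$ has density exactly $\mathfrak c$. ∎

## 5. Proof of Theorem B

### 5.1. The space

We work with triangular arrays $x=(x_{nk})_{1\le k\le n}$, where $n$ indexes rows and $k$ indexes columns. Let
$$|x|_0=\sup_n\sum_{k\le n}|x_{nk}|.$$
This is the norm of $(\bigoplus_n\ell_1^n)_{\ell_\infty}$, the block form of the sequence space studied in [10]. For $I\subset\mathbb N$, let $P_I$ be restriction to the columns in $I$, and write $P_N=P_{\{1,\dots,N\}}$. Define
$$\rho(x)=\sup\Big(\sum_i|P_{I_i}x|_0^2\Big)^{1/2},\qquad
\nu(x)=\Big(\sum_k4^k\limsup_n|x_{nk}|^2\Big)^{1/2}.$$
The supremum is over finite families of pairwise disjoint finite sets $I_i\subset\mathbb N$. Put
$$\|x\|=\big(\rho(x)^2+\nu(x)^2\big)^{1/2},\qquad Z=\{x:\|x\|<\infty\}.$$
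This is a lattice norm. The definitions give the following estimates.

- **(a)** $|x|_0\le\rho(x)\le\sum_k\sup_n|x_{nk}|$.
- **(b)** $\sum_i\|P_{I_i}x\|^2\le\|x\|^2$ whenever the sets $I_i$ are pairwise disjoint.
- **(c)** $\rho(\sum_iy_i)^2\le\sum_i\rho(y_i)^2$ whenever the $y_i$ are supported on pairwise disjoint sets of rows.

For (b), combine families of subsets of the different $I_i$ into one family. For (c), use $|P_I\sum_iy_i|_0=\max_i|P_Iy_i|_0$.

On $P_NZ$ the norm is equivalent to the supremum norm, and $P_NZ$ is isomorphic to $\ell_\infty$. Also $\|x\|=\sup_N\|P_Nx\|$. A Cauchy sequence $(x_i)$ in $Z$ converges uniformly to an array $x$, and
$$\|P_N(x-x_i)\|=\lim_l\|P_N(x_l-x_i)\|\le\limsup_l\|x_l-x_i\|\qquad\text{for every }N.$$
So $Z$ is complete.

### 5.2. The space $Z$ is Grothendieck

**Claim 1.** *$P_Nx\to x$ for every $x\in Z$.*

Otherwise there would be infinitely many disjoint finite intervals $I_i$ with $\inf_i\|P_{I_i}x\|>0$. This contradicts (b).

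**Claim 2.** *$P_N^*f\to f$ in norm for every $f\in Z^*$.*

Suppose not. By Claim 1, there is $\delta>0$ such that, for every $N$, some $x\in B_Z$ supported on finitely many columns beyond $N$ has $f(x)\ge\delta$. Any $x\in B_Z$ satisfies $\limsup_n|x_{nk}|\le2^{-k}$.

We can therefore choose $x_i\in B_Z$ and $0=N_0<N_1<\cdots$ with the following properties, choosing first $x_i$ and then $N_i$ sufficiently large:

- $f(x_i)\ge\delta$;
- $x_i$ is supported on the columns in $(N_{i-1},N_i]$;
- $|(x_i)_{nk}|\le2^{1-k}$ whenever $n>N_i$.

Write $x_i=y_i+w_i$, where $w_i$ is the part of $x_i$ in the rows $n>N_i$. Since the arrays are triangular, $y_i$ is supported on the rows in $(N_{i-1},N_i]$. By (c), (a) and the definition of $\nu$, respectively,
$$\rho\Big(\sum_{i\le m}y_i\Big)\le\sqrt m,\qquad
\rho\Big(\sum_{i\le m}w_i\Big)\le2,\qquad
\nu\Big(\sum_{i\le m}x_i\Big)\le\sqrt m.$$
Hence $m\delta\le\|f\|(2\sqrt m+2)$ for all $m$, which is impossible.

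**Claim 3.** *$P_N^{**}\Phi\to\Phi$ in norm for every $\Phi\in Z^{**}$.*

Suppose not. By Claim 2, there are $\delta>0$, disjoint finite intervals $I_i$, and $f_i\in B_{Z^*}$ with $f_i=P_{I_i}^*f_i$ and $\Phi(f_i)\ge\delta$. By (b) and the Cauchy–Schwarz inequality, $\|\sum_{i\le m}f_i\|\le\sqrt m$. Thus $m\delta\le\|\Phi\|\sqrt m$ for all $m$, which is again impossible.

Now let $(f_i)\subset B_{Z^*}$ be weak\*-null, and let $\Phi\in Z^{**}$. By Grothendieck's theorem, $P_NZ\cong\ell_\infty$ is a Grothendieck space. So $(P_N^*f_i)_i$ is weakly null for every $N$. Therefore
$$\limsup_i|\Phi(f_i)|\le\|\Phi-P_N^{**}\Phi\|\qquad\text{for every }N.$$
By Claim 3, $\Phi(f_i)\to0$. Hence $Z$ is Grothendieck.

### 5.3. The bidual contains a complemented copy of $\ell_1$

Let $e_{nk}$ be the unit vectors of $Z$ and $e_{nk}^*$ the coordinate functionals. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

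For $m\ge k$, the vector $\sum_{n=k}^me_{nk}$ has $\rho=1$ and $\nu=0$, so its norm is one. Define
$$u_k=\text{weak}^*\text{-}\lim_{m\to\mathcal U}\sum_{n=k}^me_{nk}\in B_{Z^{**}}.$$
Then $Ja=\sum_ka_ku_k$ defines a contraction $J:\ell_1\to Z^{**}$.

By (a), $\|\sum_{k\le n}\pm e_{nk}^*\|\le1$ for every $n$ and all choices of signs. So $\sum_{k\le n}|\Phi(e_{nk}^*)|\le\|\Phi\|$ for $\Phi\in Z^{**}$. Taking the limit of each column along $\mathcal U$, as in [10, §3.4], gives a contraction
$$Q:Z^{**}\to\ell_1,\qquad(Q\Phi)_k=\lim_{n\to\mathcal U}\Phi(e_{nk}^*).$$
For $n\ge\max\{k,l\}$ we have $u_k(e_{nl}^*)=\delta_{kl}$. Hence $QJ=\mathrm{id}_{\ell_1}$. Thus $J$ is an isometry, and $JQ$ is a norm-one projection onto its range.

The Grothendieck property passes to complemented subspaces, and $\ell_1$ fails it. So $Z^{**}$ is not Grothendieck. ∎
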